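# Reifenberg flattening and dimension reduction for doubling sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $n$-point subset of Hilbert space with doubling constant $K$ embeds with distortion $1+\eta$ into a Euclidean space of dimension $O_{K,\eta}(\log\log n)$. This is exponentially smaller than the dimension given by the Johnson–Lindenstrauss lemma. We also show that, in bounded dimension, Assouad's theorem for the snowflake $d^{1-\varepsilon}$ holds with distortion $\varepsilon^{-1/2}$ times any fixed iterated logarithm of $1/\varepsilon$. The exponent $1/2$ is sharp. The main tool is a Reifenberg-type composition of contractions which makes the image of a doubling set flat at small scales, so that it can be perturbed in normal directions.

## 1 Introduction

### 1.1 Background

A metric space $(X,d)$ is *$K$-doubling* if every ball can be covered by $K$ balls of half the radius. A map $f$ on $X$ has *distortion* at most $L$ if, for some $a>0$,
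$$a\,d(x,y)\le |f(x)-f(y)|\le La\,d(x,y)\qquad\text{for all }x,y\in X.$$
We write $c_2(X)$ for the least distortion of a map into Hilbert space, and $c_2^N(X)$ for that of a map into $\mathbb R^N$.

By the Johnson–Lindenstrauss lemma [JL84], $n$ points in Hilbert space embed almost isometrically in dimension $O(\log n)$. The logarithm is needed for a regular simplex, but a doubling set contains no large regular simplex. This led Lang and Plaut [LP01], and Gupta, Krauthgamer and Lee [GKL03], to ask how far the dimension of a doubling set can be reduced; see [Nao18] for a survey. To our knowledge it was open whether the doubling condition allows dimension $o(\log n)$, even at a large constant distortion. We show that dimension $O(\log\log n)$ suffices.

Our starting point is the mechanism behind the parametrization theorems of David and Toro [DT12] and Ghinassi [Ghi20]. There a flat set is parametrized by a limit of compositions of simple maps $\sigma_k$. Each map moves points almost normally to an approximating plane. As for a snowflake with small angles, lengths therefore change only by the *squares* of the angles. In [Ghi20], a chain rule recursion for the second derivatives of the compositions turns this into regularity of the limit.

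We also build our embeddings one scale at a time, by adding normal perturbations. The difficulty is that the image of a doubling set need not be close to any plane of low dimension, so there may be no normal direction to use. We therefore produce the flatness. A composition of suitable contractions, controlled by the same second derivative recursion, flattens the image without increasing the Lipschitz constant.

### 1.2 Outline of the paper and main results

Throughout, $K\ge2$, $n\ge3$ and $D=\lceil\log_2K\rceil$. The letters $c,C$ denote positive constants, which are absolute unless we say otherwise.

**Theorem A.** *Let $X$ be a $K$-doubling metric space with $n$ points and let $\eta\in(0,1)$. If*
$$N\ge C\eta^{-5}D^3\log\Big(\frac{K\log n}{\eta}\Big),$$
*then $c_2^N(X)\le(1+\eta)\,c_2(X)$. In particular, if $X$ is a subset of Hilbert space, then it embeds into $\mathbb R^N$ with distortion $1+\eta$.*

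There is also a version in which the dimension does not depend on $n$.

**Theorem B.** *Let $X$ be a $K$-doubling metric space with $n$ points. For every $N\ge CD^3$,*
$$c_2^N(X)\le C\,(K\log n)^{CD^3/N}\,c_2(X).$$

The last result concerns snowflakes. Let $\log^{(k)}$ be the $k$-th iterate of $u\mapsto\max\{1,\log u\}$, with $\log^{(0)}u=u$.

**Theorem I.** *For every $K$ and $k$ there are $N$ and $C'$, depending only on $K$ and $k$, such that every $K$-doubling metric space $(X,d)$ satisfies*
$$c_2^N(X,d^{1-\varepsilon})\le C'\,\varepsilon^{-1/2}\log^{(k)}(1/\varepsilon),\qquad 0<\varepsilon<1/2.$$

**Remark 1.1.** Naor and Neiman [NN12] obtained distortion $O(\varepsilon^{-1-\theta})$ in a dimension depending only on $K$ and $\theta>0$. They asked whether $O(\varepsilon^{-1/2})$ is possible in bounded dimension. Theorem I shows that $1/2$ is the correct exponent. It falls short of a full answer to their question by the factor $\log^{(k)}(1/\varepsilon)$.

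### 1.3 Plan of the paper

In Section 2 we state two single-scale results, Propositions 2.2 and 2.3, and deduce the main theorems from them. In Section 3 we prove the flattening theorem, Theorem 3.1, and then the two propositions. Section 4 contains consequences and comments on sharpness.

### 1.4 Motivation and related work

The closest earlier results on dimension reduction are those of Gottlieb and Krauthgamer [GK15] and of Bartal, Recht and Schulman [BRS11]. They embed a *snowflake* of a doubling subset of Hilbert space almost isometrically, in a dimension independent of $n$. That dimension blows up as the snowflake exponent tends to $1$. We borrow from these papers the treatment of a single scale: the Johnson–Lindenstrauss lemma on a net, Kirszbraun extension, trigonometric folding and cutoffs on padded partitions.

For general doubling metrics, Abraham, Bartal and Neiman [ABN08] obtained distortion $O(\log^{1+\theta}n)$ in dimension $O(D/\theta)$. Chan, Gupta and Talwar [CGT10] obtained distortion $O(\log n\sqrt{D/N})$ in dimensions $N$ between $CD\log\log n$ and $\log n$. Our Lemma 2.1 uses the local lemma as in [ABN08]. Counting halvings of volume in place of scales, as in Lemma 2.4, is in the spirit of measured descent [KLMN05].

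Assouad [Ass83] proved that snowflakes of doubling spaces embed into Euclidean spaces. Naor and Neiman [NN12] made the dimension independent of $\varepsilon$, and David and Snipes [DS13] gave a deterministic proof. The distortion $O(\varepsilon^{-1/2})$ in bounded dimension was obtained by Tao [Tao21] for the Heisenberg group and by Ryoo [Ryo20] for Carnot groups. Both use normal perturbations, an idea that goes back to Nash [Nas54], and both rely on the smooth structure of the group. Approximate tangent planes of doubling subsets of Hilbert space are studied in [DES25].

The convex function in Lemma 3.3 is a Sinkhorn potential from entropic optimal transport. That its Hessian is a covariance matrix is well known; see [CP23].

### 1.5 Further developments

We do not know whether $\log\log n$ is optimal in Theorem A. The original problem of Lang and Plaut asks whether the dependence on $n$ can be removed altogether at bounded distortion. Negative answers to it have been announced (see for instance [Sch17]), and nothing below depends on them. We have not tried to optimize the powers of $D$ and $\eta$.

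## 2 Proof of Theorems A, B and I

### 2.1 Conventions and the single-scale statements

From now on $X$ is a finite subset of a $K$-doubling space, unless stated otherwise. Balls $B(x,r)$ are closed and are always taken in the metric $d$. A set is *$s$-separated* if its mutual distances are at least $s$. Iterating the doubling condition gives
$$\#Y\le(4r/s)^D\quad\text{if }Y\subset B(x,r)\text{ is $s$-separated and }s\le r. \tag{2.1}$$
When a pair $x,y$ is understood, we write $\Delta g=g(x)-g(y)$.

Let $\kappa(m,N)$ be the least number such that every set of at most $m$ points in Hilbert space embeds into $\mathbb R^N$ with distortion at most $\kappa(m,N)$. We use the following known results.

* (Johnson–Lindenstrauss [JL84].) $\kappa(m,N)\le1+\eta$ if $N\ge C\eta^{-2}\log m$.
* (Matoušek [Mat90].) $\kappa(m,N)\le Cm^{2/N}\sqrt{(\log m)/N}$ for $3\le N\le\log m$. Hence $\kappa(m,N)\le Cm^{3/N}$ for all $N\ge3$.
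* (Bourgain [Bou85].) Every $n$-point metric space has $c_2(X)\le C\log n$.
* (Naor–Neiman [NN12].) There are $N_0$ and $C_0$, depending only on $K$, such that $c_2^{N_0}(X,d^{1-\varepsilon})\le C_0\varepsilon^{-2}$ for every $K$-doubling $X$ and $0<\varepsilon<1/2$.
* (Kirszbraun.) A Lipschitz map from a subset of a Hilbert space to a Hilbert space extends to the whole space with the same constant.

Fix an integer $I\ge10$, and set
$$\eta=1/I,\qquad J=6DI,\qquad W=60DI.$$
Fix also a number $\delta$ and an even integer $\ell$ with
$$0<\delta\le(\eta2^{-D})^8,\qquad 42D^2\le\ell\le1/\delta. \tag{2.2}$$

An *$s$-partition* is a partition into sets of diameter at most $s/4$, called *clusters*. A point $x$ is *padded* if $B(x,2\delta s)$ lies in its cluster.

A *stage* consists of a scale $R>0$, an $R$-partition $\mathcal P$ of $X$, and a $\rho$-partition $\mathcal P'$ of $X$, where $\rho=\delta^{20D}R$. A pair $(x,y)$ is *good* for the stage if $x$ is padded in both partitions and
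$$\delta^{W-30D}R\le d(x,y)\le\delta^{30D}R. \tag{2.3}$$
A *schedule* is a sequence of stages with scales $R_k=\delta^{Wk}R_0$, $k\in\mathbb Z$. A pair is *good* for the schedule if it is good for one of its stages. That stage is necessarily the one with $R_{k+1}<d(x,y)\le R_k$.

**Lemma 2.1.** *There are $IJ$ schedules such that every pair of distinct points is good for at least $(1-3\eta)IJ$ of them.*

*Proof.* We first claim that for every $s>0$ there are $J$ $s$-partitions such that each point is padded in all but at most $\eta J=6D$ of them.

Let $Y$ be a maximal $s/16$-separated set, in a fixed order. For $y\in Y$ and $j\le J$, choose independent radii $r_{y,j}$ uniformly in $[s/16,s/8]$. The $j$-th partition assigns $x$ to the first $y$ with $d(x,y)\le r_{y,j}$.

Let $X'$ be a maximal $\delta s$-separated set. Say that $x'\in X'$ is *cut* at $j$ if $|d(x',y)-r_{y,j}|\le3\delta s$ for some $y\in Y\cap B(x',s/4)$. If $x'$ is not cut at $j$, then $B(x',3\delta s)$ lies in one cluster, so every point of $B(x',\delta s)$ is padded.

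By (2.1), the probability of being cut at a given $j$ is at most $p=96\cdot16^D\delta$. By (2.2), the probability of being cut at $6D$ or more indices is then at most
$$\binom J{6D}p^{6D}\le(eIp)^{6D}\le\delta^{3D}.$$
This event is independent of the family of corresponding events for the points of $X'\setminus B(x',s/2)$. Also $\#(X'\cap B(x',s/2))\le\delta^{-2D}$. Since $e\delta^{3D}\delta^{-2D}\le1$, the Lovász local lemma proves the claim.

For $0\le i<I$ and $1\le j\le J$, the schedule $(i,j)$ has $R_0=\delta^{60Di}$ and uses the $j$-th partition at every scale. Let $d(x,y)=\delta^u$. Condition (2.3) holds for some $k$ unless $u$ is at distance less than $30D$ from $60Di+W\mathbb Z$. This excludes at most one $i$. For each other $i$, padding fails for at most $2\eta J$ values of $j$. $\square$

The first single-scale statement is for subsets of a Hilbert space $(H,\|\cdot\|)$. We assume that
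$$X\subset H,\qquad d(x,y)\le\|x-y\|\le d(x,y)/\delta, \tag{2.4}$$
and we put $\kappa=\kappa(\delta^{-2WD},\ell/2)$. Whenever (2.4) is assumed, Lipschitz constants refer to $\|\cdot\|$.

**Proposition 2.2.** *Assume (2.4), and fix a stage of scale $R$. Let $G:X\to\mathbb R^{2\ell}$ satisfy*
$$\Lambda(x):=\max\{1,\operatorname{Lip}(G|_{B(x,R)})\}\le2\quad\text{for all }x\in X.$$
*Let $Z\subset X$ have mutual distances greater than $R/2$. Then there is $G':X\to\mathbb R^{2\ell}$ such that:*

*(a) $|G'-G|\le\delta^2R$;*

*(b) $\operatorname{Lip}(G'|_{B(x,R/2)})\le\Lambda(x)+8\delta$ for all $x\in X$;*

*(c) $|\Delta G'|\ge(1/\kappa-8\delta)\|x-y\|$ for every good pair;*

*(d) $G'$ is constant on $B(z,3\delta^WR)$ for every $z\in Z$.*

The second statement needs no Hilbert structure.

**Proposition 2.3.** *Fix a stage of scale $R$, and let $0<\lambda\le1$. Let $G:X\to\mathbb R^{2\ell}$ and $f:X\to\mathbb R^{\ell/2}$ be $1$-Lipschitz for $d$. Then there is $G':X\to\mathbb R^{2\ell}$ such that $|G'-G|\le\delta^2R$ and*
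$$\begin{aligned}
|\Delta G'|&\le\big(\sqrt{1+\lambda^2}+4\delta\big)\,d(x,y)&&\text{for all pairs},\\
|\Delta G'|&\ge\lambda|\Delta f|-3\delta\,d(x,y)&&\text{for good pairs}.
\end{aligned}$$

### 2.2 Dimension reduction

A set of $n$ points can have about $n$ relevant scales. Part (d) of Proposition 2.2 ensures that only $\log_2n$ of them contribute to the Lipschitz constant.

**Lemma 2.4.** *Assume (2.4), $\#X=n$ and $8\delta\log_2n\le\eta$. For every schedule there is a $(1+2\eta)$-Lipschitz map $G:X\to\mathbb R^{2\ell}$ such that $|\Delta G|\ge(1/\kappa-9\delta)\|x-y\|$ for every good pair.*

*Proof.* Put $\nu_k(x)=\#B(x,R_k)$. Choose $k_0$ with $R_{k_0}\ge\operatorname{diam}X$, and let $G_{k_0}=0$. We construct maps $G_k$, $k\ge k_0$, such that
$$\operatorname{Lip}(G_k|_{B(x,R_k)})\le1+8\delta\log_2\frac n{\nu_k(x)}\le1+\eta\qquad\text{for all }x. \tag{2.5}$$

Suppose $G_k$ is given. Call $x$ *heavy* if $\nu_{k+1}(x)>\nu_k(x)/2$. Two heavy points cannot satisfy $2R_{k+1}<d(x,x')\le R_k/2$. Indeed, the balls $B(x,R_{k+1})$ and $B(x',R_{k+1})$ would be disjoint subsets of $B(x,R_k)\cap B(x',R_k)$. The center of the one with fewer points would then not be heavy.

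Let $Z$ be a maximal set of heavy points with mutual distances greater than $R_k/2$. By the previous paragraph, every heavy point is within $2R_{k+1}$ of $Z$. Apply Proposition 2.2 to $G_k$, $Z$ and the $k$-th stage, and call the result $G_{k+1}$.

If $x$ is heavy, then $G_{k+1}$ is constant on $B(x,R_{k+1})$ by (d). Otherwise $\nu_{k+1}(x)\le\nu_k(x)/2$, and (b) applies. In both cases (2.5) holds for $k+1$.

By (a), the maps converge to a limit $G$, with $|G-G_k|\le2\delta^2R_k$. Let $R_{k+1}<d(x,y)\le R_k$. Then
$$|\Delta G-\Delta G_{k+1}|\le4\delta^2R_{k+1}\le\delta\|x-y\|. \tag{2.6}$$
The lower bound for good pairs follows from (c) and (2.6).

For the upper bound, suppose first that $d(x,y)\le R_k/2$. Then (b), (2.5) and (2.6) give $|\Delta G|\le(1+\eta+9\delta)\|x-y\|$. If instead $d(x,y)>R_k/2$, then (2.5) gives
$$|\Delta G|\le(1+\eta)\|x-y\|+4\delta^2R_k\le(1+\eta+\delta)\|x-y\|.$$
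Since $9\delta\le\eta$, this proves the lemma. $\square$

*Proof of Theorems A and B.* Identify $X$ with a subset of Hilbert space on which $d\le\|\cdot\|\le c_2(X)\,d$. Take
$$\delta=\frac{c\,(\eta2^{-D})^8}{\log n},$$
with $c$ small. Then $8\delta\log_2n\le\eta$, and (2.4) holds by Bourgain's theorem.

Apply Lemma 2.4 to each schedule from Lemma 2.1, and take the direct sum of the resulting maps. Provided that $9\delta<1/\kappa$, this gives
$$c_2^{\,2\ell IJ}(X)\le\frac{1+2\eta}{\sqrt{1-3\eta}\,(1/\kappa-9\delta)}\;c_2(X). \tag{2.7}$$

For Theorem A, note that $\log(\delta^{-2WD})=120D^2\eta^{-1}\log(1/\delta)$. So $\kappa\le1+\eta$ for an even integer $\ell\ge42D^2$ with $\ell\le C\eta^{-3}D^2\log(1/\delta)$. We have $\eta^{-3}D^2\le\delta^{-3/8}$, so $\ell\le1/\delta$ when $c$ is small. The factor in (2.7) is then at most $1+C\eta$, and
$$2\ell IJ\le C\eta^{-5}D^3\log(K\log n/\eta).$$
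Replacing $\eta$ by a suitable smaller number of the form $1/I$ proves Theorem A.

For Theorem B, take $I=10$, so that $2\ell IJ=1200D\ell$. Let $\ell$ be the largest even integer not exceeding $\min\{N/(1200D),1/\delta\}$. If $N\ge CD^3$, then $\ell\ge14400D^2$. Matoušek's bound gives
$$\kappa\le C\delta^{-7200D^2/\ell}\le C\delta^{-1/2}.$$
Hence $9\delta\le1/(2\kappa)$ when $c$ is small, and (2.7) yields $c_2^N(X)\le C\kappa\,c_2(X)$.

If the minimum defining $\ell$ is $1/\delta$, then $\kappa\le C$. Otherwise $\kappa\le C\delta^{-CD^3/N}\le C(K\log n)^{CD^3/N}$. $\square$

### 2.3 Snowflakes

Let $\Gamma_N(\varepsilon)$ be the supremum of $c_2^N(X,d^{1-\varepsilon})$ over all finite subsets $X$ of $K$-doubling spaces.

**Lemma 2.5.** *For every $N$ there are $N'\ge N$, $C'$ and $\varepsilon_0>0$, depending only on $K$ and $N$, with the following property. Let $0<\varepsilon\le\varepsilon_0$ and $\varepsilon'=1/\log(1/\varepsilon)$. If $\Gamma_N(\varepsilon')\le1/\varepsilon$, then*
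$$\sqrt\varepsilon\;\Gamma_{N'}(\varepsilon)\le C'\sqrt{\varepsilon'}\;\Gamma_N(\varepsilon').$$

*Proof.* In this proof the constants $c_1,c_2$, and the required smallness of $\varepsilon$, depend on $K$ and $N$. Take
$$I=10,\qquad\delta=\varepsilon^2,\qquad\ell=42D^2+2N,\qquad\lambda^2=\varepsilon\log(1/\varepsilon).$$
Then (2.2) holds for small $\varepsilon$. Write $\Gamma=\Gamma_N(\varepsilon')$, and choose $F:X\to\mathbb R^N$ with
$$d(x,y)^{1-\varepsilon'}/\Gamma\le|\Delta F|\le d(x,y)^{1-\varepsilon'}.$$

Fix a schedule. On a maximal $R_{k+1}$-separated subset of $X$, the map $R_k^{\varepsilon'}F$ is Lipschitz with constant $\delta^{-W\varepsilon'}=e^{2W}$. Extend each coordinate to $X$ with the same constant, and divide by $e^{2W}\sqrt N$. We obtain a $1$-Lipschitz map $f_k:X\to\mathbb R^N\subset\mathbb R^{\ell/2}$.

Let $(x,y)$ be good for the $k$-th stage. The points of the separated set nearest to $x$ and $y$ are at a mutual distance between $d(x,y)/2$ and $R_k$. Therefore
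$$|\Delta f_k|\ge\frac{c_1}\Gamma d(x,y)-2R_{k+1}\ge\Big(\frac{c_1}\Gamma-\delta\Big)d(x,y).$$

Put $\Lambda_k=R_k^{-\varepsilon}$. For small $\varepsilon$,
$$\sqrt{1+\lambda^2}+4\delta\le1+\lambda^2\le e^{2W\lambda^2}=\Lambda_{k+1}/\Lambda_k\le2.$$
Start from $G_{k_0}=0$, where $R_{k_0}\ge\operatorname{diam}X$. Given a $\Lambda_k$-Lipschitz map $G_k$, apply Proposition 2.3 to $G_k/\Lambda_k$ and $f_k$, and multiply the result by $\Lambda_k$. The new map $G_{k+1}$ is $\Lambda_{k+1}$-Lipschitz, and $|G_{k+1}-G_k|\le\delta^2\Lambda_kR_k$. Let $G$ be the limit.

Suppose that $R_{k+1}<d(x,y)\le R_k$. Then $\Lambda_k\le d(x,y)^{-\varepsilon}\le2\Lambda_k$, and
$$|\Delta G-\Delta G_{k+1}|\le4\delta^2\Lambda_{k+1}R_{k+1}\le\delta\Lambda_k\,d(x,y).$$
It follows that $|\Delta G|\le3d(x,y)^{1-\varepsilon}$. If the pair is good, we also have
$$|\Delta G|\ge\Big(\frac{c_1\lambda}\Gamma-5\delta\Big)\Lambda_k\,d(x,y)\ge\frac{c_2\lambda}\Gamma\,d(x,y)^{1-\varepsilon},$$
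because $\lambda/\Gamma\ge\varepsilon^{3/2}$ and $\delta=\varepsilon^2$.

The direct sum over the schedules of Lemma 2.1 has distortion at most $C'\Gamma/\lambda$, in dimension $N'=2\ell IJ$. Since $\lambda=\sqrt{\varepsilon/\varepsilon'}$, the lemma follows. $\square$

*Proof of Theorem I.* We show by induction that there are $N_k\ge N_0$ and $C_k$, depending only on $K$ and $k$, such that
$$\Gamma_{N_k}(\varepsilon)\le C_k\,\varepsilon^{-1/2}\big(\log^{(k)}(1/\varepsilon)\big)^2,\qquad0<\varepsilon<1/2. \tag{2.8}$$
The case $k=0$ follows from the theorem of Naor and Neiman.

Assume (2.8). For small $\varepsilon$ it gives $\Gamma_{N_k}(\varepsilon')\le C_k\log^{5/2}(1/\varepsilon)\le1/\varepsilon$. Lemma 2.5 then yields (2.8) for $k+1$ and small $\varepsilon$. The remaining values of $\varepsilon$ are bounded away from $0$, and are covered by the case $k=0$.

Since $(\log^{(k+1)}u)^2\le\log^{(k)}u$ for $u\ge1$, the theorem holds for all finite subsets of a $K$-doubling space, with uniform constants. Normalize these embeddings to be $1$-Lipschitz for $d^{1-\varepsilon}$ and to vanish at a fixed point. By Tychonoff's theorem they have a pointwise cluster point, which embeds the whole space. $\square$

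## 3 The more technical result on flattening

### 3.1 Statement of the flattening theorem

We write $\nabla P$ and $\nabla^2P$ for the first and second derivatives of a map $P$. They are measured in the operator norm for linear and bilinear maps, respectively.

**Theorem 3.1.** *Let $\ell\ge2$ and $0<\delta<1/2$, and let $E\subset\mathbb R^{2\ell}$ have at most $m$ points. Put*
$$t=\big\lceil100\,\ell^2m^{2/\ell}\log(1/\delta)\big\rceil.$$
*There is a smooth $1$-Lipschitz map $P:\mathbb R^{2\ell}\to\mathbb R^{2\ell}$ with $|P-\mathrm{id}|\le t$ and $\|\nabla^2P\|\le2\ell t$, which has the following property. For each $y\in E$ there is a linear map $Q_y$ such that*
$$\|Q_y\|\le1,\qquad\operatorname{rank}Q_y<\ell,\qquad\|\nabla P(y)-Q_y\|\le\delta. \tag{3.1}$$

Thus, near each point of $E$, the image of $P$ is close to a plane of less than half the ambient dimension. Two features matter. The Lipschitz constant is at most $1$, and $m$ enters only through the small power $m^{2/\ell}$.

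**Corollary 3.2.** *Assume (2.2), and let $E\subset\mathbb R^{2\ell}$ have at most $\delta^{-21D^2}$ points. There is a smooth $1$-Lipschitz map $P$ satisfying (3.1) for all $y\in E$, with $|P-\mathrm{id}|\le\delta^3$ and $\|\nabla^2P\|\le\delta^{-15}$.*

*Proof.* Here $m^{2/\ell}\le1/\delta$, so $2\ell t\le400\,\delta^{-4}\log(1/\delta)\le\delta^{-6}$. Apply Theorem 3.1 to $\delta^{-9}E$, and replace $P$ by $y\mapsto\delta^9P(\delta^{-9}y)$. $\square$

### 3.2 Estimates on the contractions

The map $P$ will be a composition of the following maps. Recall that the norm of the exterior power $\wedge^\ell T$ is the product of the $\ell$ largest singular values of $T$. This norm is submultiplicative.

**Lemma 3.3.** *Let $N=2\ell\ge4$ and $y_1,\dots,y_m\in\mathbb R^N$. There is a smooth $1$-Lipschitz map $\sigma:\mathbb R^N\to\mathbb R^N$ such that $|\sigma-\mathrm{id}|\le1$, $\|\nabla^2\sigma\|\le N$, and*
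$$\|\wedge^\ell\nabla\sigma(y_j)\|\le1-\frac{m^{-2/\ell}}{100\,\ell},\qquad j=1,\dots,m. \tag{3.2}$$

*Proof.* Let $\gamma$ be the uniform probability measure on $[-1,1]^N$. For $a\in\mathbb R^m$, set
$$Z_a(\xi)=\sum_je^{\langle y_j,\xi\rangle-a_j},\qquad\Psi(a)=\int\log Z_a\,d\gamma+\frac1m\sum_ja_j.$$
The function $\Psi$ is unchanged if the same constant is added to all the $a_j$. On the hyperplane $\sum a_j=0$ we have
$$\Psi(a)\ge-\min_ja_j-\sqrt N\max_j|y_j|,$$
which tends to infinity with $|a|$. Hence $\Psi$ has a minimizer $a$.

Put $p_j(\xi)=e^{\langle y_j,\xi\rangle-a_j}/Z_a(\xi)$, so that $0<p_j\le1$. The equations $\partial_j\Psi(a)=0$ say that $\int p_j\,d\gamma=1/m$.

Now define
$$\varphi(y)=\log\int\frac{e^{\langle y,\xi\rangle}}{Z_a(\xi)}\,d\gamma(\xi),\qquad d\mu_y=\frac{e^{\langle y,\xi\rangle-\varphi(y)}}{Z_a(\xi)}\,d\gamma(\xi).$$
The derivatives $\nabla\varphi(y)$, $\nabla^2\varphi(y)$ and $\nabla^3\varphi(y)$ are the mean, the covariance and the third central moment of the probability measure $\mu_y$. Since $\mu_y$ is supported in the cube,
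$$|\nabla\varphi|\le\sqrt N,\qquad\nabla^2\varphi\ge0,\qquad\operatorname{tr}\nabla^2\varphi\le N,\qquad\|\nabla^3\varphi\|\le2N^{3/2}.$$
Let $\sigma=\mathrm{id}-N^{-1}\nabla\varphi$. Then $\nabla\sigma$ is symmetric, with eigenvalues in $[0,1]$. This proves all the assertions except (3.2).

Fix $j$, and let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $\nabla^2\varphi(y_j)$. The measure $\mu_{y_j}=mp_j\gamma$ has Lebesgue density at most $m2^{-N}$. Its differential entropy is therefore at least $\log(2^N/m)$. Gaussian measures maximize entropy for a given covariance, so
$$\log\frac{2^N}m\le\frac12\log\big((2\pi e)^N\lambda_1\cdots\lambda_N\big).$$
Hence $\lambda_1\cdots\lambda_N\ge5^{-N}m^{-2}$.

By the trace bound and the inequality between arithmetic and geometric means, $\lambda_1\cdots\lambda_\ell\le2^\ell$. It follows that
$$\lambda_{\ell+1}^\ell\ge\lambda_{\ell+1}\cdots\lambda_N\ge50^{-\ell}m^{-2}.$$
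The $\ell$ largest singular values of $\nabla\sigma(y_j)$ are the numbers $1-\lambda_i/N$ with $i>\ell$. Their product is at most $1-\lambda_{\ell+1}/N$, which gives (3.2). $\square$

*Proof of Theorem 3.1.* Let $P_0=\mathrm{id}$ and $P_{i+1}=\sigma_i\circ P_i$, where $\sigma_i$ is given by Lemma 3.3 for the points of $P_i(E)$. Each $P_i$ is $1$-Lipschitz, and $|P_i-\mathrm{id}|\le i$.

As in [Ghi20, Section 3], we estimate second derivatives through the recursion
$$\nabla^2P_{i+1}[u,v]=\nabla^2\sigma_i(P_i)[\nabla P_i\,u,\nabla P_i\,v]+\nabla\sigma_i(P_i)\,\nabla^2P_i[u,v].$$
All first derivatives have norm at most $1$, so $\|\nabla^2P_i\|\le2\ell i$.

Take $P=P_t$. For $y\in E$, the chain rule and (3.2) give
$$\|\wedge^\ell\nabla P(y)\|\le\exp\Big(-\frac{t\,m^{-2/\ell}}{100\,\ell}\Big)\le\delta^\ell.$$
So the $\ell$-th largest singular value of $\nabla P(y)$ is at most $\delta$. We obtain $Q_y$ by keeping the $\ell-1$ largest terms of the singular value decomposition. $\square$

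### 3.3 Gluing and folding

We return to the conventions of Section 2.1.

**Lemma 3.4.** *Let $A\subset X$ be equipped with an $s$-partition. Let $g,\tilde g:A\to\mathbb R^{2\ell}$ satisfy $|\tilde g-g|\le\delta^2s/2$. Then there is $g':A\to\mathbb R^{2\ell}$ with $|g'-g|\le|\tilde g-g|$ such that:*

*(i) $g'=\tilde g$ on $A\cap B(x,\delta s)$ whenever $x$ is padded;*

*(ii) $|\Delta g'|\le\max\{|\Delta g|,|\Delta\tilde g|\}+\delta\,d(x,y)$ if $x,y$ are in the same cluster;*

*(iii) $|\Delta g'|\le|\Delta g|+\delta\,d(x,y)$ if $x,y$ are in different clusters.*

*Proof.* Let $A_x$ be the cluster of $x$. Put
$$\chi(x)=\min\Big\{1,\frac{d(x,A\setminus A_x)}{\delta s}\Big\},\qquad g'=g+\chi\,(\tilde g-g),$$
with $\chi=1$ if $A_x=A$. Property (i) is immediate.

Within a cluster we have $|\Delta\chi|\le d(x,y)/(\delta s)$ and
$$\Delta g'=(1-\chi(x))\Delta g+\chi(x)\Delta\tilde g+\Delta\chi\,(\tilde g-g)(y),$$
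which gives (ii). For points in different clusters, both $\chi(x)$ and $\chi(y)$ are at most $d(x,y)/(\delta s)$, which gives (iii). $\square$

To keep the perturbations small, we fold them onto a torus. Put $b=\delta^4\rho$, and define $\Theta:\mathbb R^{\ell/2}\to\mathbb C^{\ell/2}=\mathbb R^\ell$ by
$$\Theta(u)=\big(be^{iu_1/b},\dots,be^{iu_{\ell/2}/b}\big).$$
This map is $1$-Lipschitz. It satisfies $|\Theta|\le b\sqrt\ell\le\delta^3\rho$, and
$$|\Theta(u)-\Theta(v)|\ge(1-\delta)|u-v|\qquad\text{if }|u-v|\le\delta^5\rho. \tag{3.3}$$

### 3.4 Proof of Propositions 2.2 and 2.3

In both proofs we rescale so that $R=1$ and $\rho=\delta^{20D}$. We begin with the simpler one.

*Proof of Proposition 2.3.* Fix a cluster $A$ of $\mathcal P$, and let $Y$ be a maximal $\rho$-separated subset of $A$. By (2.1), $\#Y\le\delta^{-21D^2}$. Let $P$ be given by Corollary 3.2 for $E=G(Y)$, and put $g=P\circ G$ on $A$. Then $g$ is $1$-Lipschitz and $|g-G|\le\delta^3$.

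Let $A'$ be a cluster of the partition induced on $A$ by $\mathcal P'$. Choose $y_0\in Y$ with $A'\subset B(y_0,2\rho)$, and write $Q=Q_{G(y_0)}$. On the Euclidean ball of radius $2\rho$ about $G(y_0)$,
$$\|\nabla P-Q\|\le\delta+2\rho\,\delta^{-15}\le2\delta.$$
So $g-Q\circ G$ is $2\delta$-Lipschitz on $A'$.

Let $U$ be a linear isometry from $\mathbb R^\ell$ into the orthogonal complement of the range of $Q$. On $A'$, define
$$\tilde g=g+\lambda\,U\circ\Theta\circ f.$$
By Pythagoras' theorem, for $x,y\in A'$,
$$\lambda|\Delta(\Theta\circ f)|-2\delta\,d(x,y)\le|\Delta\tilde g|\le\big(\sqrt{1+\lambda^2}+2\delta\big)d(x,y).$$
For a good pair we have $|\Delta f|\le\delta^5\rho$. By (3.3), the left side is then at least $\lambda|\Delta f|-3\delta\,d(x,y)$.

Since $|\tilde g-g|\le\delta^3\rho$, we can apply Lemma 3.4 on $A$ with $s=\rho$. It gives a map $G_A$ with Lipschitz constant at most $\sqrt{1+\lambda^2}+3\delta$ and $|G_A-G|\le2\delta^3$.

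Apply Lemma 3.4 again, on $X$ with $s=1$, to $G$ and the map that equals $G_A$ on each cluster $A$. The result $G'$ satisfies the required upper bounds. A good pair lies in a single set $A'$, and by (i) we have $G'=\tilde g$ at both of its points. This gives the lower bound. $\square$

For Proposition 2.2 the Lipschitz constant must barely increase. We achieve this by building the perturbation from the part of the Hilbert norm that $G$ does not already use. This requires $G$ to be nearly linear on small clusters.

*Proof of Proposition 2.2.* We may assume that $H$ is finite dimensional. Fix a cluster $A$ of $\mathcal P$, and put
$$\Lambda_A=\max\{1,\operatorname{Lip}(G|_A)\}\le2.$$
Let $g_0:H\to\mathbb R^{2\ell}$ be a $1$-Lipschitz extension of $\Lambda_A^{-1}G|_A$.

*Step 1: smoothing.* Let $V$ be the affine span of a maximal $\delta^4$-separated subset of $A$, and let $\Pi$ be the orthogonal projection onto $V$. By (2.1), $\dim V\le\delta^{-5D}$. By (2.4), $\|x-\Pi x\|\le\delta^3$ for $x\in A$.

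Let $\xi$ be a standard Gaussian vector in the linear space parallel to $V$. With $\tau=\delta^{6D}$, define
$$g_1(x)=\mathbb E\,g_0(\Pi x+\tau\xi).$$
Then $g_1$ is smooth and $1$-Lipschitz on $H$, and on $A$ we have
$$|g_1-g_0|\le\delta^3+\tau\sqrt{\dim V}\le2\delta^3.$$
For $u,v$ parallel to $V$, differentiating the Gaussian density gives
$$\nabla^2g_1(x)[u,v]=\tau^{-1}\,\mathbb E\big[\langle\xi,v\rangle\,\nabla(g_0|_V)(\Pi x+\tau\xi)\,u\big].$$
The map $g_1$ is constant in the directions orthogonal to $V$. Hence $\|\nabla^2g_1\|\le\delta^{-6D}$.

*Step 2: flattening.* Let $Y$ be a maximal $\rho$-separated subset of $A$, so that $\#Y\le\delta^{-21D^2}$. Let $P$ be given by Corollary 3.2 for $E=g_1(Y)$, and put $g=P\circ g_1$. Then $g$ is $1$-Lipschitz, $|g-g_0|\le3\delta^3$ on $A$, and
$$\|\nabla^2g\|\le\delta^{-15}+\delta^{-6D}\le\delta^{-16D}.$$

Let $A'$ be a cluster of the partition induced on $A$ by $\mathcal P'$. Choose $y_0\in Y$ with $A'\subset B(y_0,2\rho)$, and set
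$$T=Q_{g_1(y_0)}\circ\nabla g_1(y_0):H\to\mathbb R^{2\ell}.$$
Then $\|T\|\le1$ and $\operatorname{rank}T<\ell$. By (2.4), $A'$ lies in the Hilbert ball of radius $2\rho/\delta$ about $y_0$. On this ball,
$$\|\nabla g-T\|\le\delta+2\rho\,\delta^{-1-16D}\le2\delta.$$
Thus $g-T$ is $2\delta$-Lipschitz on $A'$.

*Step 3: the normal perturbation.* Let $S=(\mathrm{id}-T^*T)^{1/2}$, so that
$$|Tv|^2+\|Sv\|^2=\|v\|^2\qquad\text{for all }v\in H. \tag{3.4}$$
Let $\mathcal N$ be a maximal $\delta^W$-separated subset of $A'$. By (2.1), $\#\mathcal N\le\delta^{-2WD}$. By the definition of $\kappa$ and Kirszbraun's theorem, there is a $1$-Lipschitz map $\zeta:H\to\mathbb R^{\ell/2}$ with
$$|\zeta(Sx')-\zeta(Sy')|\ge\|S(x'-y')\|/\kappa\qquad\text{for }x',y'\in\mathcal N.$$
Let $U$ be a linear isometry from $\mathbb R^\ell$ into the orthogonal complement of the range of $T$. On $A'$, define
$$h=\Theta\circ\zeta\circ S,\qquad\tilde g=g+U\circ h.$$

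By Step 2 and Pythagoras' theorem, for $x,y\in A'$,
$$\Big|\,|\Delta\tilde g|-\big(|T(x-y)|^2+|\Delta h|^2\big)^{1/2}\Big|\le2\delta\|x-y\|. \tag{3.5}$$
Since $|\Delta h|\le\|S(x-y)\|$, (3.4) and (3.5) show that $\tilde g$ is $(1+2\delta)$-Lipschitz on $A'$.

Now let $(x,y)$ be a good pair in $A'$. By (2.3) and (2.4), both points are within Hilbert distance $\delta^{W-1}\le\delta\|x-y\|$ of $\mathcal N$. Therefore
$$|\zeta(Sx)-\zeta(Sy)|\ge\|S(x-y)\|/\kappa-4\delta\|x-y\|.$$
Moreover $\|x-y\|\le\delta^{30D-1}\le\delta^5\rho$, so (3.3) gives
$$|\Delta h|\ge\|S(x-y)\|/\kappa-5\delta\|x-y\|.$$
Since $\kappa\ge1$, (3.4) and (3.5) now yield
$$|\Delta\tilde g|\ge(1/\kappa-7\delta)\|x-y\|. \tag{3.6}$$

*Step 4: gluing.* Apply Lemma 3.4 on $A$ to $g$ and $\tilde g$, with $s=\rho$, and multiply the result by $\Lambda_A$. Because $d\le\|\cdot\|$, we obtain a map $G_A$ with
$$\operatorname{Lip}G_A\le\Lambda_A+6\delta,\qquad|G_A-G|\le8\delta^3.$$
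Apply Lemma 3.4 on $X$, with $s=1$, to $G$ and the map that equals $G_A$ on each cluster $A$. Call the result $G^*$. Then $|G^*-G|\le8\delta^3$.

A cluster $A$ that meets $B(x,1/2)$ lies in $B(x,1)$, so $\Lambda_A\le\Lambda(x)$. Hence
$$\operatorname{Lip}(G^*|_{B(x,1/2)})\le\Lambda(x)+7\delta\le3. \tag{3.7}$$
By Lemma 3.4(i), $G^*=\Lambda_A\tilde g$ at both points of a good pair. Since $\Lambda_A\ge1$, the bound (3.6) holds for $G^*$ too.

*Step 5: collapsing near $Z$.* Let $\pi$ be the nearest point projection of $\mathbb R^{2\ell}$ onto the closed ball of radius $9\delta^{W-1}$ about $0$. The map $u\mapsto u-\pi(u)$ is $1$-Lipschitz. The balls $B(z,1/8)$, $z\in Z$, together with the remaining singletons, form a $1$-partition in which each $z\in Z$ is padded. Define
$$\tilde G=G^*-\pi\big(G^*-G^*(z)\big)\quad\text{on }B(z,1/8),$$
and $\tilde G=G^*$ elsewhere.

Within each cluster, $|\Delta\tilde G|\le|\Delta G^*|$. By (2.4) and (3.7), $\tilde G$ is constant on $B(z,3\delta^W)$. Let $G'$ be given by Lemma 3.4 for $G^*$ and $\tilde G$, with $s=1$. Then (d) follows from Lemma 3.4(i), and (b) follows from (3.7).

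Finally, $|G'-G^*|\le9\delta^{W-1}\le\delta^3$, which gives (a). For a good pair we have $18\delta^{W-1}\le\delta\|x-y\|$, so (c) follows from (3.6). $\square$

## 4 Remarks and complements

### 4.1 General doubling metrics

Gupta, Krauthgamer and Lee [GKL03] proved that every $K$-doubling space with $n$ points has $c_2(X)\le C_K\sqrt{\log n}$, where $C_K$ depends only on $K$. Together with Theorems A and B, this gives the following.

**Corollary 4.1.** *Let $X$ be a $K$-doubling metric space with $n$ points.*

*(i) $X$ embeds with distortion $C_K\sqrt{\log n}$ in dimension $CD^3\log(K\log n)$.*

*(ii) For every $\theta\in(0,1)$, $X$ embeds with distortion $C_K(\log n)^{1/2+\theta}$ in dimension $\lceil CD^3/\theta\rceil$.*

For fixed $K$, part (i) improves the distortion $\log n/\sqrt{\log\log n}$ obtained in [CGT10] in the same dimension. Part (ii) lowers the exponent $1+\theta$ of [ABN08] to $1/2+\theta$.

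### 4.2 Sharpness of the results

There are doubling spaces with $n$ points, with an absolute doubling constant, for which $c_2(X)\ge c\sqrt{\log n}$ [GKL03]. Hence the distortion in Corollary 4.1(i) has the optimal order, and the exponent $1/2$ in (ii) cannot be lowered.

Similarly, there is a doubling space with $c_2(X,d^{1-\varepsilon})\ge c\,\varepsilon^{-1/2}$; see [LMN05] and [NN12]. So the exponent in Theorem I is optimal even if the dimension is unrestricted. The iterated logarithm remains because each application of Lemma 2.5 increases both the dimension and the constant. We do not know whether it can be removed.

## References

[ABN08] I. Abraham, Y. Bartal and O. Neiman. Embedding metric spaces in their intrinsic dimension. *Proc. SODA*, 2008.

[Ass83] P. Assouad. Plongements lipschitziens dans $\mathbb R^n$. *Bull. Soc. Math. France* 111, 1983.

[Bou85] J. Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. *Israel J. Math.* 52, 1985.

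[BRS11] Y. Bartal, B. Recht and L. J. Schulman. Dimensionality reduction: beyond the Johnson–Lindenstrauss bound. *Proc. SODA*, 2011.

[CGT10] T.-H. H. Chan, A. Gupta and K. Talwar. Ultra-low-dimensional embeddings for doubling metrics. *J. ACM* 57, 2010.

[CP23] S. Chewi and A.-A. Pooladian. An entropic generalization of Caffarelli's contraction theorem via covariance inequalities. *C. R. Math.* 361, 2023.

[DES25] G. C. David, S. Eriksson-Bique and R. Schul. Coarse and pointwise tangent fields. Preprint, 2025.

[DS13] G. David and M. Snipes. A non-probabilistic proof of the Assouad embedding theorem with bounds on the dimension. *Anal. Geom. Metr. Spaces* 1, 2013.

[DT12] G. David and T. Toro. Reifenberg parameterizations for sets with holes. *Mem. Amer. Math. Soc.* 215(1012), 2012.

[Ghi20] S. Ghinassi. Sufficient conditions for $C^{1,\alpha}$ parametrization and rectifiability. *Ann. Acad. Sci. Fenn. Math.* 45, 2020. arXiv:1709.06015.

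[GK15] L.-A. Gottlieb and R. Krauthgamer. A nonlinear approach to dimension reduction. *Discrete Comput. Geom.* 54, 2015.

[GKL03] A. Gupta, R. Krauthgamer and J. R. Lee. Bounded geometries, fractals, and low-distortion embeddings. *Proc. FOCS*, 2003.

[JL84] W. B. Johnson and J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. *Contemp. Math.* 26, 1984.

[KLMN05] R. Krauthgamer, J. R. Lee, M. Mendel and A. Naor. Measured descent: a new embedding method for finite metrics. *Geom. Funct. Anal.* 15, 2005.

[LMN05] J. R. Lee, M. Mendel and A. Naor. Metric structures in $L_1$: dimension, snowflakes, and average distortion. *European J. Combin.* 26, 2005.

[LP01] U. Lang and C. Plaut. Bilipschitz embeddings of metric spaces into space forms. *Geom. Dedicata* 87, 2001.

[Mat90] J. Matoušek. Bi-Lipschitz embeddings into low-dimensional Euclidean spaces. *Comment. Math. Univ. Carolin.* 31, 1990.

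[Nao18] A. Naor. Metric dimension reduction: a snapshot of the Ribe program. *Proc. ICM*, 2018.

[Nas54] J. Nash. $C^1$ isometric imbeddings. *Ann. of Math.* 60, 1954.

[NN12] A. Naor and O. Neiman. Assouad's theorem with dimension independent of the snowflaking. *Rev. Mat. Iberoam.* 28, 2012.

[Ryo20] S.-Y. Ryoo. Embedding snowflakes of Carnot groups into bounded dimensional Euclidean spaces with optimal distortion. arXiv preprint, 2020.

[Sch17] A. Schioppa. An example of a doubling "inherently" infinite-dimensional subset of $l_2$. arXiv preprint, 2017.

[Tao21] T. Tao. Embedding the Heisenberg group into a bounded-dimensional Euclidean space with optimal distortion. *Rev. Mat. Iberoam.* 37, 2021.
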